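\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calK}{\mathcal K}
\newcommand{\calP}{\mathcal P}
\newcommand{\Bord}{\mathbf{Bord}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\co}{\mathrm{co}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Cobordism Hypothesis without Morse Theory}
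\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This article proves the cobordism hypothesis of Baez and Dolan \cite{BD} in the form
given to it by Lurie \cite[\S2.4]{Lurie}: in every dimension, for every tangential
structure, and as an equivalence of higher categories. We use neither handle
decompositions nor normal forms for critical points. A submanifold of Euclidean space
is locally the graph of a function, and we analyze graphs by an induction whose
geometric tools are Sard's theorem and straight-line homotopies.

\tableofcontents

\subsection*{Terminology}

Spaces are $\infty$-groupoids, and their limits and colimits are homotopy limits and
colimits. An {\it equivalence} of multisimplicial spaces is a degreewise equivalence.
A {\it Segal equivalence} is a map inverted by $\Map(-,D)$ whenever $D$ satisfies the
Segal condition in every direction. A {\it Segal pushout} is a square which all these
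functors carry to pullbacks. We write $\boxtimes$ for the external product of
multisimplicial spaces, and identify $(\infty,m)$-categories with complete $m$-fold
Segal spaces.

An $(\infty,m)$-category {\it has adjoints} if its $r$-morphisms have left and right
adjoints for $0<r<m$. A symmetric monoidal one {\it has duals} if, in addition, its
objects are dualizable. The space of objects of $\calC$ is denoted $\calC^\sim$.

\subsection*{Prerequisites}

We quote two results of higher category theory, stated as Theorems \ref{gray} and
\ref{loubaton}. They concern the Gray tensor product and double categories, and make
no reference to manifolds. We also use standard facts about sheaves and about
delooping, recalled where they are needed. No result of \cite{Lurie} is assumed.

\section{Higher Categories in Cubical Form}

It is easier to cut a manifold along a grid than to cut it into globular pieces. We
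therefore begin by converting a higher category with adjoints into a cubical object in
which all directions play the same role. The case of two directions is treated in
\S\ref{sec-squares}, and the general case in \S\ref{sec-pliable}.

\subsection{Squares and Companions}\label{sec-squares}

For an $(\infty,\omega)$-category $K$, let $[K,k]$ be the $(\infty,\omega)$-category
with objects $0,\dots,k$ freely generated by a copy of $K$ from each $a-1$ to $a$.

\begin{theorem}\label{gray}
The Gray tensor product $\otimes$ is a biclosed monoidal structure on
$(\infty,\omega)$-categories, with unit $[0]$, for which $[q]\otimes[p]$ is the
classical Gray product, a $2$-category. Moreover:
\begin{itemize}
\item[$(a)$] Collapsing each $K\otimes\{a\}$ in $K\otimes[k]$ to a point yields
$[K,k]$, naturally in $K$ and $[k]$.
\item[$(b)$] If the morphisms of $\calE$ of dimensions $1,\dots,r+1$ have left and
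right adjoints, then so do the morphisms of dimensions $1,\dots,r$ in each of the two
internal mapping objects from $[k]$ to $\calE$.
\end{itemize}
\end{theorem}

For the monoidal structure and $(a)$, see \cite{Campion} and \cite[\S1.4]{Loubaton}.
For $(b)$ with $k=1$, see \cite[\S7]{JFS}, \cite[\S6.1]{Masuda} and
\cite[Proposition 3.2]{JFR}. Larger $k$ are obtained by fiber products, and the
existence of adjoints is stable under limits by \cite{RV}.

Let $X$ be a double Segal space. We call the points of $X_{1,0}$ {\it horizontal
arrows} and those of $X_{0,1}$ {\it vertical arrows}. Following \cite{GP04,Ruit}, a
horizontal arrow $F:a\to b$ is a {\it companion} of a vertical arrow $f:a\to b$ if
there are squares
\[
\begin{array}{ccc} a&=&a\\ \|&&\downarrow{\scriptstyle f}\\ a&\xrightarrow{F}&b\end{array}
\qquad\qquad
\begin{array}{ccc} a&\xrightarrow{F}&b\\ {\scriptstyle f}\downarrow&&\|\\ b&=&b\end{array}
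\]
whose two composites are homotopic, relative to their boundaries, to the identity
squares of $F$ and $f$. Companions in the double Segal space obtained by reversing one
direction are called {\it conjoints}.

\begin{notation}
For a bisimplicial space $X$ and a map of simplicial spaces $K\to X_{0,\bullet}$, put
\[ (X|K)_{p,q}=X_{p,q}\times_{(X_{0,q})^{p+1}}(K_q)^{p+1}. \]
Let $X^g=X|X_{0,0}$, with $X_{0,0}$ regarded as constant. If $Y_{0,\bullet}$ is
constant, then $\Map(Y,X^g)\simeq\Map(Y,X)$. For an $(\infty,2)$-category $\calK$, put
$\Sq(\calK)_{p,q}=\Map([q]\otimes[p],\calK)$, and let $\Gr$ be the left adjoint of
$\Sq$.
\end{notation}

The rows and columns of $\Sq(\calK)$ are complete Segal spaces, and
$\Sq(\calK)^g=\calK$. A conjoint pair in $\Sq(\calK)$ is an adjunction in $\calK$.

\begin{theorem}[Loubaton]\label{loubaton}
Let $X$ be a double Segal space in which each $X_{p,\bullet}$ is complete and every
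vertical arrow has a companion.
\begin{itemize}
\item[$(a)$] The functor $X_{0,\bullet}\to\Gr X$ is essentially surjective, and the
unit induces an equivalence $X\simeq\Sq(\Gr X)|X_{0,\bullet}$.
\item[$(b)$] The functor $\Sq$ is fully faithful. Its essential image contains $X$ if
each $X_{\bullet,q}$ is complete and every horizontal arrow is a companion.
\end{itemize}
\end{theorem}

Part $(a)$ is the effectivity theorem for $(1,1)$-double categories in
\cite{Loubaton}, and $(b)$ is Proposition 3.4.23 there; see also \cite[\S3]{LR}.
Bordism categories are not complete, so we need to remove that hypothesis.

\begin{corollary}\label{glob2}
If every vertical arrow of a double Segal space $X$ has a companion, then $\Gr$
inverts $X^g\to X$.
\end{corollary}

\begin{proof}
Write $X_{0,\bullet}$ as a sifted colimit of finite disjoint unions $K$ of simplices.
Both $X|K$ and $(X|K)^g$ commute with sifted colimits in $K$, and each $X|K$ satisfies
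the hypothesis. We may thus assume that $X_{0,\bullet}=K$. Since $K$ has a discrete set
of objects and only identity isomorphisms, completion of Segal spaces preserves fiber
products over $K$. Completing each $X_{p,\bullet}$ therefore yields a double Segal
space with the same vertical arrows, and changes neither $\Gr X$ nor $\Gr X^g$.

Now Theorem \ref{loubaton}$(a)$ shows that $X^g\to\Sq(\Gr X)^g=\Gr X$ is fully
faithful and essentially surjective. Hence
$\Map(X^g,\Sq\calK)\simeq\Map(X^g,\calK)\simeq\Map(\Gr X,\calK)$ for every $\calK$.
\end{proof}

\begin{lemma}\label{rotate}
The bisimplicial spaces $\Sq(\calK)$, where $\calK$ has adjoints, form a class which is
closed under limits, transposition, and reversal of either direction. If $\rho$ denotes
transposition followed by reversal of the second direction, then
$\rho\Sq(\calK)\simeq\Sq(\calK)$, naturally in such $\calK$.
\end{lemma}

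\begin{proof}
Closure under limits holds because $\Sq$ is a fully faithful right adjoint. The
transpose of $\Sq(\calK)$ is $\Sq(\calK^{\co})$, where $\co$ reverses $2$-morphisms.
Companion pairs in $\rho\Sq(\calK)$ are therefore adjunctions, so Theorem
\ref{loubaton}$(b)$ places $\rho\Sq(\calK)$ in the image of $\Sq$. On that image
$(-)^g$ is inverse to $\Sq$, and $(\rho\Sq\calK)^g=(\calK^{\co})^{\co}=\calK$. Finally,
$\rho$ and transposition generate the symmetries of the square.
\end{proof}

\subsection{Pliable Multisimplicial Spaces}\label{sec-pliable}

An {\it $(i,j)$-slice} of an $m$-simplicial space is a bisimplicial space obtained by
fixing the degrees in all directions other than $i$ and $j$.

\begin{definition}
An $m$-simplicial space $D$ is {\it pliable} if it is Segal in every direction and each
of its slices is of the form $\Sq(\calK)$, where $\calK$ has adjoints. A
{\it $\calP$-equivalence} is a map inverted by $\Map(-,D)$ for every pliable $D$.
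\end{definition}

\begin{remark}\label{formal}
We will use the following observations constantly.
\begin{itemize}
\item[$(1)$] Segal equivalences are $\calP$-equivalences. The $\calP$-equivalences
satisfy two-out-of-three, and are stable under colimits and under permuting or
reversing directions.
\item[$(2)$] A map which is a $\calP$-equivalence in each fixed degree of one direction
is a $\calP$-equivalence. Indeed, $\Map(X,D)$ is a limit of the spaces
$\Map(X_l,D_{l'})$, and each $D_{l'}$ is pliable.
\item[$(3)$] The bisimplicial set $\Sq[1]$ consists in degree $(p,q)$ of the monotone
maps $[p]\times[q]\to[1]$. The inclusion of either of its two nondegenerate edges is a
$\calP$-equivalence, since $\Sq$ is fully faithful.
\end{itemize}
\end{remark}

Call an $m$-simplicial space {\it globular} if, for $i<j$, its part of degree $0$ in
direction $i$ is constant in direction $j$. Let $G_{ij}$ apply $(-)^g$ to the
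$(i,j)$-slices, and let $G$ apply all the $G_{ij}$ with $i<j$ in lexicographic order.
Each step imposes one constancy condition and preserves the earlier ones. Thus $GD$ is
globular, and $\Map(Y,GD)\simeq\Map(Y,D)$ for globular $Y$.

For pointed $D$, let $\Omega D$ be the fiber of $D_1\to D_0\times D_0$, formed in the
first direction. It is pliable if $D$ is, and $G\Omega D\simeq\Omega GD$.

\begin{proposition}\label{nerve}
Every $(\infty,m)$-category $\calE$ with adjoints is equivalent to $GD$ for some
pliable $D$.
\end{proposition}

\begin{proof}
Set $D_{k_1,\dots,k_m}=\Map([k_m]\otimes\cdots\otimes[k_1],\calE)$. Repeated use of
Theorem \ref{gray}$(a)$ gives
$(GD)_{k_1,\dots,k_m}=\Map([\cdots[[k_m],k_{m-1}]\cdots,k_1],\calE)$, which is the
$m$-fold Segal space of $\calE$.

An $(i,i+1)$-slice of $D$ is $\Sq(\calK)$, where $\calK$ is obtained from $\calE$ by
forming $m-2$ internal mapping objects and passing to the underlying
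$(\infty,2)$-category. By Theorem \ref{gray}$(b)$, $\calK$ has adjoints. The naturality
in Lemma \ref{rotate} now shows that $D$ is equivalent to its rotation by $\rho$ in any
two adjacent directions. These rotations carry any pair of directions to an adjacent
pair, so all slices have the required form.
\end{proof}

\section{Formulation of the Cobordism Hypothesis}

In \S\ref{sec-pictures} we attach a multisimplicial space to any local notion of
picture in $\R^m$. We apply this to submanifolds in \S\ref{sec-tangles}, and compare the
cubical and globular versions of the result. Bordism categories are defined, and the
main theorems stated, in \S\ref{sec-statement}.

\subsection{Grids and Pictures}\label{sec-pictures}

Our moduli spaces are {\it smooth sets}, that is, sheaves of sets on the category of
smooth manifolds. An element of $A(B)$ is a {\it family} parametrized by $B$. We regard
$A$ as a space by means of its smooth singular complex. We need four facts.
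\begin{itemize}
\item[(S1)] An inclusion $A'\subseteq A$ is an equivalence if every compact family in
$A$ can be deformed into $A'$ in such a way that subfamilies lying in $A'$ stay there.
\item[(S2)] Pullbacks along maps with the concordance lifting property are homotopy
pullbacks.
\item[(S3)] The singular complex extends to the $\infty$-topos of sheaves of spaces on
manifolds as the left adjoint of the constant sheaf functor. Equivalences in this
$\infty$-topos are detected by the stalks at the origins of the $\R^q$.
\item[(S4)] A locally surjective map $A'\to A$ is an equivalence if its fibers are
{\it convex}, meaning that two families with the same image are joined over that image
by a natural straight-line homotopy.
\end{itemize}
For (S1) and (S2), see \cite[\S2.4 and Appendix A]{MW}; for (S3), see \cite{ADH}. To get
(S4), observe that $A$ is the colimit of the \v{C}ech nerve of $A'\to A$, each term of
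which deformation retracts onto the diagonal $A'$. We cite (S4) by the words ``by
convexity''.

\begin{definition}\label{pictures}
A {\it sheaf of pictures} $F$ on $\R^m$ consists of a sheaf of sets on $B\times\R^m$ for
each manifold $B$, with functorial pullbacks in $B$ which are given by restriction for
open inclusions. Each section $\varphi$ over an open set $O$ is equipped with open sets
$O_I(\varphi)\subseteq O$, for $I\subseteq\{1,\dots,m\}$, compatibly with restriction
and pullback. We require:
\begin{itemize}
\item[$(i)$] $O_\emptyset=O$, and $O_I\subseteq O_{I'}$ when $I'\subseteq I$.
\item[$(ii)$] If $B$ is a point, $t\in\R^I$ and $i\notin I$, then for almost every
$s\in\R$ we have $O_I\cap\{z_I=t,\ z_i=s\}\subseteq O_{I\cup\{i\}}$.
\end{itemize}
A {\it morphism} is a natural map $\pi$ with $O_I(\varphi)\subseteq O_I(\pi\varphi)$.
An {\it open subsheaf} is a subsheaf defined by an open condition on the points of $O$,
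compatible with restriction and pullback.
\end{definition}

The set $O_I$ is where the picture can be cut in all the directions of $I$ at once. In
every example below, $(ii)$ follows from Sard's theorem.

\begin{definition}
A {\it grid} of degree $(k_1,\dots,k_m)$ consists of real numbers
$t^i_0\le\dots\le t^i_{k_i}$, called {\it cuts}, for each direction $i$. Its {\it box}
is $\prod_i[t^i_0,t^i_{k_i}]$. For $z$ in the box, $I(z)$ is the set of $i$ such that
$z_i$ is a cut in direction $i$. A {\it cell} of $F$ is a grid together with a germ of
a picture $\varphi$ along its box, such that $z\in O_{I(z)}(\varphi)$ for all $z$ in the
box. The same definition over a base $B$, with cuts depending smoothly on $B$, gives an
$m$-simplicial smooth set $N(F)$. Faces delete cuts, and degeneracies repeat them.
\end{definition}

\subsection{Tangles}\label{sec-tangles}

Fix a topological space $X$ with a real vector bundle $\zeta$ of rank $n$, and put
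$m=k+n$. A {\it tangle} in $O\subseteq B\times\R^m$ is a submanifold $W$, closed in $O$
and submersive over $B$ with $n$-dimensional fibers, together with a continuous bundle
map from its vertical tangent bundle to $\zeta$ which is invertible on fibers. Let $O_I$
be the complement of the set of points of $W$ at which $z_I:W\to\R^I$ fails to be a
fiberwise submersion. This is a sheaf of pictures. We write $T_k^X$, or simply $T$, for
its multisimplicial space of cells. The cells with $W$ empty form a contractible
subobject, which serves as base point. Cubical bordism categories of this kind appear in
\cite{BM,SP}.

Let $R$ be an initial segment of the lexicographically ordered set of pairs $i<j$, and
set
\[ I^R=I\cup\{j:(i,j)\in R\text{ for some }i\in I\}. \]
Let $T(R)\subseteq T$ consist of the cells with $z\in O_{I(z)^R}$ for all $z$ in the
box. When $R$ contains all pairs we write $T^g$; this is the usual globularity condition
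on bordisms \cite[\S5]{CS}.

\begin{proposition}\label{tangles}
Each $T(R)$ is Segal in every direction. If $(i,j)$ is the first pair outside $R$ and
$R'=R\cup\{(i,j)\}$, then $T(R')\simeq G_{ij}T(R)$, and every vertical arrow in an
$(i,j)$-slice of $T(R)$ has a companion.
\end{proposition}

\begin{proof}
We can make all cuts distinct by (S1), replacing $t_a$ by $t_a+a\epsilon$. By
reparametrizing the axes we can then fix the grid.

With the grid fixed, restriction to a union of cuts in one direction has the
concordance lifting property. To see this, take a concordance of germs along these
cuts, with parameter $s$. Near each point $z$ there is a lift of $\partial_s$, vertical
over $B$, which is tangent to $W$ and annihilates the coordinates in $I(z)^R$. Nearby
points $z'$ have $I(z')\subseteq I(z)$, so these lifts can be combined by a partition of
unity. Cut off the $\R^m$-component away from the given cuts. The resulting isotopy
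preserves the grid and the conditions defining $T(R)$, and it induces the given
concordance of submanifolds. Apply it to the whole cell, and adjust the bundle map by
homotopy extension.

Germs glue, so the Segal condition follows from (S2). In an $(i,j)$-slice,
$T(R')_{p,q}$ is the inverse image of $(T(R')_{0,q})^{p+1}$ in $T(R)_{p,q}$, and this is
a homotopy pullback by (S2). The conditions defining $T(R')_{0,q}$ are not affected by
inserting cuts in direction $j$. Sliding all these cuts to the first one therefore gives
$T(R')_{0,q}\simeq T(R')_{0,0}=T(R)_{0,0}$. This proves that $T(R')\simeq G_{ij}T(R)$.

Now take a vertical arrow, with its cut in direction $i$ at $0$. Pulling back along
$z_i\mapsto\lambda z_i$, for $\lambda$ going from $1$ to $0$, deforms it into a product
$\R\times W_0$. Write $(h,z')$ for the coordinates on the ambient space of $W_0$, with
$h$ in direction $j$. After reparametrizing $h$, we may assume that $W_0$ is defined for
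all $h\in\R$, that the two cuts are $h=\pm2$, and that any values with $|h|>1$ could
serve as cuts. Put
\[ W=\{z:(z_i+z_j,z')\in W_0\}, \]
with the bundle map transported by the shear. Keep the cuts in the directions $z'$, and
allow any grid in the $(i,j)$-plane whose vertices satisfy $|z_i+z_j|>1$.

These are cells of $T(R)$. Indeed, the coordinates of $I(z)^R$ other than $i$ and $j$
are submersive on $W_0$, which suffices unless $I(z)^R$ contains both $i$ and $j$. In
that case either $z$ lies over a vertex, so that $|h|>1$, or $I(z)$ contains a direction
less than $i$. Either way those coordinates together with $h$ are submersive on $W_0$.

The signs of $z_i+z_j$ at the vertices form a monotone map $[p]\times[q]\to[1]$, and the
grids with given signs form a nonempty convex set. We thus obtain a map from $\Sq[1]$ to
the slice. Undoing the shear joins the image of its vertical edge to the given arrow,
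which therefore has a companion.
\end{proof}

\begin{corollary}\label{compare}
The object $T^g$ is an $m$-fold Segal space with adjoints. For pointed pliable $D$,
restriction gives an equivalence $\Map_*(T,D)\simeq\Map_*(T^g,GD)$.
\end{corollary}

\begin{proof}
We have $T^g\simeq GT$, and each $T(R')\to T(R)$ is a $\calP$-equivalence by Corollary
\ref{glob2}. It remains to find adjoints for $i$-morphisms, where $0<i<m$. Let $R$
consist of the pairs preceding $(i,i+1)$. The $(i,i+1)$-slices of $T(R)$ are invariant
under transposition and reversal. Hence a horizontal arrow is the companion of a
vertical arrow having a conjoint, and is also the conjoint of a vertical arrow having a
companion. The companion and the conjoint of one arrow are adjoint \cite{GP04}.
\end{proof}

\subsection{The Cobordism Hypothesis}\label{sec-statement}

A symmetric monoidal $(\infty,n)$-category $\calC$ has connected deloopings $B^k\calC$,
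which are pointed $(\infty,k+n)$-categories with $\Omega B^{k+1}\calC\simeq B^k\calC$.
Symmetric monoidal functors are the same as compatible sequences of pointed functors
between deloopings \cite[Chapter 3]{Masuda}. If $\calC$ has duals, then each $B^k\calC$
has adjoints.

Sending $W$ to $\{0\}\times W$, with cuts $\pm1$ in the new first direction, defines maps
$T_k\to\Omega T_{k+1}$ and $T^g_k\to\Omega T^g_{k+1}$.

\begin{definition}
The symmetric monoidal $(\infty,n)$-category $\Bord_n^{(X,\zeta)}$ has as its $k$th
delooping the completion of $\varinjlim_l\Omega^{l-k}T^g_l$. If $X$ is a point and
$\zeta=\R^n$, we write $\Bord_n^{\fr}$. Its object $\ast$ is given by $W=\R^n$ with the
standard frame and one cut at $0$ in each direction.
\end{definition}

Thus bordisms are submanifolds of $(-1,1)^\infty\times\R^n$, as in
\cite[\S2.2]{Lurie}. The definition is the tower of Calaque and Scheimbauer
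\cite[\S7]{CS}, with germs in place of collars. Since the pairs $(k,k)$ are cofinal
among the pairs $k\le l$, the space of symmetric monoidal functors is
\begin{equation}\label{tower}
\varprojlim_{k\le l}\Map_*(\Omega^{l-k}T_l^g,B^k\calC)
\simeq\varprojlim_k\Map_*(T_k^g,B^k\calC).
\end{equation}

\begin{theorem}[Cobordism Hypothesis]\label{main}
For a symmetric monoidal $(\infty,n)$-category $\calC$ with duals, evaluation at $\ast$
is an equivalence $\Fun^\otimes(\Bord_n^{\fr},\calC)\to\calC^\sim$.
\end{theorem}

The group $O(n)$ acts on framings, and hence on $\calC^\sim$.

\begin{theorem}[Cobordism Hypothesis with Tangential Structure]\label{mainX}
Let $\calC$ be as above, let $X$ be a CW complex, and let $\widetilde X$ be the bundle
of orthonormal frames for an inner product on $\zeta$. Evaluation at points is an
equivalence
\[ \Fun^\otimes(\Bord_n^{(X,\zeta)},\calC)\simeq\Map_{O(n)}(\widetilde X,\calC^\sim). \]
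\end{theorem}

For $n\ge1$ the bordism categories have duals, by Corollary \ref{compare}. For an
arbitrary target, the theorems therefore hold with $\calC^\sim$ replaced by the space of
fully dualizable objects.

\begin{remark}
The argument outlined in \cite[\S3]{Lurie} goes by induction on $n$ and filters
bordisms by Morse index. It needs the contractibility of Igusa's space of framed
functions, for which Eliashberg and Mishachev later gave a geometric proof \cite{EM}. It
also needs an unfolding theorem, now established by Haugseng and Nikolaus \cite{HN}, a
presentation of each stage of the filtration by handles and cancellations, and an
exchange principle for adjunctions. Grady and Pavlov \cite{GPgeom} avoid the direct use
of framed functions by first proving a locality theorem \cite{GPlocal}, but retain the
index filtration and the exchange principle. The argument of Ayala and Francis \cite{AF}
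is conditional on a conjecture about factorization homology.

We follow Grady and Pavlov in proving locality first. All of the Morse theory, and the
inductive analysis of the $O(n)$-action, is then replaced by Theorem \ref{graphs}. The
cost is our use of Theorems \ref{gray} and \ref{loubaton}. The passage through tangles of
increasing codimension comes from \cite{BD,AF}; for descent in the tangent direction of a
one-dimensional tangle, compare \cite{AFone}.
\end{remark}

\section{Proof of the Cobordism Hypothesis}

The proof has four parts.
\begin{itemize}
\item[$(1)$] Subdividing grids shows that $N(F)$ satisfies excision
(\S\ref{sec-excision}).
\item[$(2)$] The graphs of all functions $\R^d\to\R^c$ form an object which is
$\calP$-equivalent to a single $c$-cube (\S\ref{sec-graphs}). This is the main step.
\item[$(3)$] Consequently, maps out of framed tangles form a locally constant sheaf on
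the Stiefel manifold (\S\ref{sec-planes}).
\item[$(4)$] The Stiefel manifolds become contractible as the codimension grows, which
gives the theorems (\S\ref{sec-stable}).
\end{itemize}

\subsection{Excision}\label{sec-excision}

The following is a version of the locality theorem of \cite{GPlocal}.

\begin{proposition}[Excision]\label{excision}
Let $\pi:F'\to F$ be a morphism of sheaves of pictures, and let $F^\circ\subseteq F$ be
an open subsheaf. Suppose that, at every point $w$ of every $B\times\R^m$, the map $\pi$
is a bijection from the germs outside $\pi^{-1}F^\circ$ to the germs outside $F^\circ$,
and that for these germs $w\in O_I(\varphi)$ if and only if $w\in O_I(\pi\varphi)$. Then
$N(F)$ is a Segal pushout of $N(F')\leftarrow N(\pi^{-1}F^\circ)\to N(F^\circ)$.
\end{proposition}

In particular, a cover of $F$ by two open subsheaves gives a Segal pushout.

\begin{corollary}\label{sheaf}
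Let $V\mapsto F^V$ send the open subsets of a topological space to open subsheaves of
$F$, preserving binary intersections and nonempty unions. Let $D$ be Segal in every
direction. Then the spaces of extensions to $N(F^V)$ of a fixed map
$N(F^\emptyset)\to D$ form a sheaf.
\end{corollary}

\begin{proof}
It suffices to consider the empty cover, covers by two sets, and directed covers. The
first case is clear, the second is excision, and the third holds because boxes are
compact.
\end{proof}

We prove Proposition \ref{excision} on stalks. This suffices by (S3). A stalk functor
and its right adjoint both preserve Segal objects, so stalks commute with Segal
localization. The singular complex preserves Segal equivalences because its right adjoint
preserves Segal objects.

Fix $q$. The germs of $F$ at the points of $\{0\}\times\R^m\subseteq\R^q\times\R^m$ form
an \'etale space $E\to\R^m$. It has open subsets $E_I$ which satisfy $(i)$ and $(ii)$ of
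Definition \ref{pictures} along local sections. Call any such datum a {\it system}. The
stalk of $N(F)$ is the multisimplicial set $N(E)$ of pairs $(t,\varphi)$, where $t$ is a
germ at $0\in\R^q$ of a family of grids, and $\varphi$ is a section of $E$ over the box
of $t(0)$ with $\varphi(z)\in E_{I(z)}$.

\begin{lemma}\label{subdivide}
Let $E'$ and $E''$ be systems which are open in a system $E$, with
$E_I=E'_I\cup E''_I$ for all $I$. Then $N(E')\cup N(E'')\to N(E)$ is a Segal
equivalence.
\end{lemma}

\begin{proof}
Take finitely many cells $(t,\varphi)$ of $N(E)$. Every point $z$ of one of their boxes
has a neighborhood on which $I(-)\subseteq I(z)$, and which $\varphi$ carries into
$E'_{I(z)}$ or into $E''_{I(z)}$. Choose finitely many constant {\it new cuts} in each
direction, distinct from the values at $0$ of the old ones, and so closely spaced that
they divide each box into closed pieces lying in such neighborhoods. Choosing them one
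at a time and using $(ii)$, we can also arrange the following for each of the three
systems $\widetilde E$:
\begin{itemize}
\item[$(*)$] If $\varphi(z)\in\widetilde E_I$ with $I\subseteq I(z)$, and $z$ lies on new
cuts in the directions $J$, then $\varphi(z)\in\widetilde E_{I\cup J}$.
\end{itemize}
Say that a cell {\it straddles} a new cut $s$ if $s$ lies strictly between the values at
$0$ of its first and last cuts in that direction. Let $A$ be generated from the given
cells by simplicial operators and by insertion of straddled new cuts. By $(*)$ we have
$A\subseteq N(E)$, and $A'=A\cap(N(E')\cup N(E''))$ is also closed under insertion. The
subobject $A^0\subseteq A$ of cells straddling no new cut lies in $A'$, by $(*)$ and the
choice of spacing.

We claim that $A^0\to A$ and $A^0\to A'$ are Segal equivalences. Fix a new cut $s$, and
fix the degrees in the other directions. A nondegenerate simplex which straddles $s$ and
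does not have $s$ as a vertex arises from a unique simplex by deleting $s$. We can
therefore recover all simplices from those not straddling $s$ by attaching the
straddling simplices with vertex $s$, in order of dimension, along the inner horn at $s$.
The cells not straddling $s$ are still closed under insertion, so we can repeat this for
the other new cuts. This proves the claim.

Thus $A'\to A$ is a Segal equivalence. The finite subobjects $A$ exhaust $N(E)$, and we
pass to the filtered colimit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{excision}]
Let $\pi:E'\to E$ and $E^\circ$ be the associated systems. Let $\overline E{}'$ be the
space $E'$ equipped with the subsets $\pi^{-1}E_I$. It is covered, in the sense of Lemma
\ref{subdivide}, by the system $E'$ and by its own open part $\pi^{-1}E^\circ$. By that
lemma we may replace $E'$ by $\overline E{}'$.

The local homeomorphism $\pi$ identifies $E'-\pi^{-1}E^\circ$ with $C=E-E^\circ$. Fix a
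map from $N(E^\circ)$ to a Segal object $D$. For $V$ open in $C$, let $S(V)$ be its space
of extensions to $N(E^\circ\cup V)$, and define $S'(V)$ likewise using $E'$. By Lemma
\ref{subdivide} and compactness of boxes, $S$ and $S'$ are sheaves on $C$.

Suppose that $V=\pi(Q)\cap C$, where $Q\subseteq E'$ is open and $\pi|Q$ is injective.
The lemma identifies both $S(V)$ and $S'(V)$ with the space of extensions from
$N(Q\cap\pi^{-1}E^\circ)$ to $N(Q)$. Such $V$ form a covering sieve, so
$S(C)\to S'(C)$ is an equivalence.
\end{proof}

\subsection{Graphs of Functions}\label{sec-graphs}

A {\it brick} in $\Hom(\R^d,\R^c)$ is a product of nonempty open intervals, possibly
unbounded, one for each matrix entry.

\begin{definition}
For a brick $U$, a cell of the $(d+c)$-simplicial smooth set $\Gamma^U_{d,c}$ consists
of:
\begin{itemize}
\item a grid in $\R^d$, with box $P$;
\item a germ along $P$ of a smooth map $p=(p_1,\dots,p_c):\R^d\to\R^c$ with $dp\in U$;
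\item for each $j\le c$, a list $t^j_0\le\dots\le t^j_{l_j}$ of {\it levels} of $p_j$.
\end{itemize}
At a point of $P$, we call the coordinate $x_i$ {\it active} if its value is one of its
cuts, and the function $p_j$ {\it active} if its value is one of its levels. We require
the differentials of the active functions to be linearly independent at every point of
$P$. A cell is {\it flat} if no $p_j$ is ever active. The flat cells form a subobject
$\Phi^U_{d,c}$. We omit $U$ when it is all of $\Hom(\R^d,\R^c)$.
\end{definition}

Let $\square^c$ denote $\Delta^1\boxtimes\dots\boxtimes\Delta^1$ ($c$ factors), extended
constantly in any other directions. Recording which levels lie above the values of $p_j$
gives an equivalence $\Phi^U_{d,c}\to\square^c$. Indeed, we can shrink $P$ to a point and
translate it to the origin, after which each fiber is convex and nonempty.

\begin{theorem}\label{graphs}
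The inclusion $\Phi^U_{d,c}\to\Gamma^U_{d,c}$ is a $\calP$-equivalence.
\end{theorem}

\begin{example}
Take $d=c=1$ and $U=(0,\infty)$. Up to a contractible choice, a cell is determined by
which vertices of the grid in the plane lie above the graph. Thus $\Gamma^U_{1,1}$ is
$\Sq[1]$ with one direction reversed, and the theorem says that an arrow has a unique
conjoint. For $U=(-\infty,0)$ we get a companion instead. When $U=\R$ the function may
have critical points of any kind. But they lie between the levels, where the function is
subject only to linear inequalities, and so they contribute nothing. We find
$\Gamma_{1,1}$ by gluing the two previous cases along their common edge.
\end{example}

\begin{proof}[Proof of Theorem \ref{graphs}]
We use induction on $d+c$. If $d=0$ or $c=0$, every cell is flat. Assume that $d,c\ge1$,
and drop these subscripts. Write $p=(p',f)$ with $f=p_c$, and let $U'$ be the brick of
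derivatives of $p'$. Whenever we use \S\ref{sec-excision}, we fix the numbers of levels
and regard $p$ and its levels as a picture on $\R^d$. Its set $O_I$ is where the $x_i$
with $i\in I$ and the active $p_j$ have independent differentials. This is permitted by
Remark \ref{formal}$(2)$.

\medskip\noindent{\it Step 1: cells on which $f$ is never active.}
Let $\Gamma^U[\emptyset]$ consist of these cells. Forget $f$ and its levels, remembering
only which levels lie above $f$. By convexity, this is an equivalence
$\Gamma^U[\emptyset]\to\Gamma^{U'}_{d,c-1}\boxtimes\Delta^1$. By induction,
$\Phi^U\to\Gamma^U[\emptyset]$ is a $\calP$-equivalence. This holds for every brick, so
$\Gamma^U[\emptyset]\to\Gamma[\emptyset]$ is a $\calP$-equivalence as well.

\medskip\noindent{\it Step 2: moving the constraint to the level sets.}
Let $H\subseteq\Hom(\R^d,\R^c)$ consist of the maps with nonzero last component. For
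$\Lambda\subseteq H$ open, let $\Gamma[\Lambda]\subseteq\Gamma$ consist of the cells with
$dp\in\Lambda$ wherever $f$ is active. The two open conditions ``$dp\in U$'' and ``$f$ is
not active'' exhibit $\Gamma[U\cap H]$ as a Segal pushout of
$\Gamma^U\leftarrow\Gamma^U[\emptyset]\to\Gamma[\emptyset]$. By Step 1,
$\Gamma^U\to\Gamma[U\cap H]$ is a $\calP$-equivalence. It therefore suffices to prove:
\begin{itemize}
\item[$(\dagger)$] For every open $\Lambda\subseteq H$, the map
$\Gamma[\emptyset]\to\Gamma[\Lambda]$ is a $\calP$-equivalence.
\end{itemize}

\medskip\noindent{\it Step 3: localizing in the derivative.}
By Corollary \ref{sheaf}, the extensions to $\Gamma[\Lambda]$ of a map from
$\Gamma[\emptyset]$ to a pliable object form a sheaf on the manifold $H$. Equivalences
of sheaves on a manifold are detected on stalks \cite[\S7.2]{HTT}, so we need
$(\dagger)$ only for a basis of open sets.

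After permuting and reflecting the $x_i$, we may work where $\partial f/\partial x_d>0$.
Write $x=(x',x_d)$. A linear map in this region has a unique expression
\[
\lambda_{\mu,\kappa}(x)=(\mu'(x'),0)+(x_d-\gamma(x'))\,\kappa,
\]
where $\mu=(\mu',\gamma)\in\Hom(\R^{d-1},\R^c)$ and
$\kappa\in K_+=\R^{c-1}\times(0,\infty)$. In these coordinates we may take
$\Lambda=U_0\times K$, with $U_0$ a brick and $K\subseteq K_+$ open, convex and
nonempty.

\medskip\noindent{\it Step 4: the linear model.}
Fix $\mu\in U_0$. Let $Z=Z(K)\subseteq\Gamma[\Lambda]$ consist of the cells such that
$p=\lambda_{\mu,\kappa}$ for some $\kappa\in K$, all cuts of $x'$ are $0$, and no
component of $p'$ is ever active. Record the positions of $p'$ among its levels, and
compare the levels of $f$ with its values at the cuts of $x_d$. This gives a map
\[ Z\to\square^{c-1}\boxtimes\Sq[1]^{\mathrm{rev}}, \]
where the direction of $x_d$ is reversed in the last factor. For each $\kappa$, the cuts
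and levels with a given record form a nonempty convex set, so this map is an
equivalence. The same is true of the analogous object $Z(\{\kappa\})$.

The subobject $Z\cap\Gamma[\emptyset]$ corresponds to $\square^{c-1}\boxtimes\Delta^1$,
and maps by an equivalence to $\Phi$. Its inclusion into $Z$ is a $\calP$-equivalence by
Remark \ref{formal}$(3)$, and its inclusion into $\Gamma[\emptyset]$ is one by Step 1. It
remains to show that $Z\to\Gamma[\Lambda]$ is a $\calP$-equivalence. We do this with the
number $l+1$ of levels of $f$ fixed, and indicate $l$ by a subscript.

\medskip\noindent{\it Step 5: reduction to one level.}
Restricting both sides to distinct levels $t_0<\dots<t_l$ does not change their homotopy
types, by (S1). Put $t_{-1}=-\infty$ and $t_{l+1}=\infty$. For $0\le a\le l$, let $A_a$
consist of the cells on which $t_{a-1}<f<t_{a+1}$. Only consecutive $A_a$ intersect. By
excision, $\bigcup A_a\to\Gamma[\Lambda]_l$ is a Segal equivalence. So is
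$\bigcup(Z_l\cap A_a)\to Z_l$, because it is the external product of $\square^{c-1}$ with
the inclusion of the spine of $\Delta^{l+1}$. We may therefore compare the two sides on
the pieces and on their intersections.

By convexity, forgetting $f$ and its levels is an equivalence
$A_a\cap A_{a+1}\to\Gamma_{d,c-1}$. It carries the part lying in $Z_l$ by an equivalence
to $\Phi_{d,c-1}$, so the inductive hypothesis deals with the intersections. Again by
convexity, forgetting all levels of $f$ except $t_a$ identifies $Z_l\cap A_a\to A_a$ with
$Z_0\to\Gamma[\Lambda]_0$.

We are reduced to $l=0$. We may take the single level to be $0$, by translating $f$ in
the target and by convexity in the source. Denote the resulting inclusion by
$Z_0(K)\to Y(K)$, and write $M=f^{-1}(0)$.

\medskip\noindent{\it Step 6: straightening near the level set.}
For $\kappa\in K$, let $Y^\kappa\subseteq Y(K)$ consist of the cells with
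$\partial p/\partial x_d=\kappa$ near $M\cap P$. We claim that this inclusion is an
equivalence.

Take a compact family in $Y(K)$. Near $M\cap P$ the hypersurface $M$ is a graph
$x_d=g(x')$. Use the coordinates $x'$ and $u=x_d-g(x')$ there. Let $\chi:\R\to[0,1]$ be a
compactly supported smooth function equal to $1$ near $0$. For $0\le s\le1$ and small
$\epsilon$, put
\[
p^s(x',u)=p(x',u)+s\,\chi(u/\epsilon)\bigl(p(x',0)+u\kappa-p(x',u)\bigr).
\]
Where it is modified, the last component $f^s$ has the sign of $u$, so its zero set is
still $M$. Along $M$ the parameter $\mu$ of $dp^s$ is unchanged, and
$\partial p^s/\partial x_d$ moves within $K$ to $\kappa$. Families in $Y^\kappa$ stay in
$Y^\kappa$.

We must check that the active functions remain independent for small $\epsilon$. If not,
there is a sequence of failures with $\epsilon\to0$, all with the same set of active
functions, which converges to a point of $M\cap P$. At that point these functions and $f$
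are active. Hence those other than $f$ restrict to functions with independent
differentials on $M$. On the support of the modification, the $x'$-derivatives of $p^s$
at fixed $u$ differ from those of $p|M$ by $O(\epsilon)$. So, late in the sequence, the
active functions other than $f^s$ are independent along the hypersurface on which $u$ is
constant. If $f^s$ is active too, then $u=0$ and $df^s$ is a nonzero multiple of $du$.
This contradicts the failure, and (S1) proves the claim.

Let $e=(0,\dots,0,1)\in K_+$. The claim shows that all maps in
\[ Y^\kappa\to Y(K)\to Y(K_+)\leftarrow Y^e \]
are equivalences. By Step 4 the corresponding maps of linear models are equivalences. We
are reduced to the inclusion $Z_0(\{e\})\to Y^e$.

\medskip\noindent{\it Step 7: lowering the dimension.}
Near a point of $M$, a picture defining $Y^e$ has a unique expression
\[ p(x',x_d)=\bigl(q(x'),\ x_d-g(x')\bigr),\qquad d(q,g)\in U_0. \]
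The same formula defines a map $\Gamma^{U_0}_{d-1,c}\to Y^e$, under which the levels of
$g$ become the cuts of $x_d$. The independence conditions agree: $x_d$ and $x_d-g$ are
both active exactly at the points of $M$ where $g$ is active, and either one alone is
independent of all functions of $x'$. Excision, with $F^\circ$ defined by $f\ne0$, gives a
Segal pushout
\[
\begin{array}{ccc}
(\Gamma^{U_0}_{d-1,c})^\circ&\longrightarrow&\Gamma^{U_0}_{d-1,c}\\
\downarrow&&\downarrow\\
(Y^e)^\circ&\longrightarrow&Y^e.
\end{array}
\]
Each object on the left splits into two parts according to the sign of $f$. By convexity,
the parts of the upper object are equivalent to
$\Gamma^{U_0'}_{d-1,c-1}\boxtimes\Delta^0$, and those of the lower one to
$\Gamma_{d,c-1}$. The left map restricts to an equivalence on the cells where $p'$ is
never active, since these form two copies of $\square^{c-1}$ on each side. By induction
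the left map is a $\calP$-equivalence, and hence so is the right map.

Finally, $Z_0(\{e\})\to Y^e$ lifts to $\Phi^{U_0}_{d-1,c}$ by taking $(q,g)=\mu$. The lift
is an equivalence, as both sides are equivalent to $\square^c$. The inductive hypothesis
for $(d-1,c)$ completes the proof.
\end{proof}

\subsection{Varying the Tangent Plane}\label{sec-planes}

Let $V_k$ be the manifold of injective linear maps $\R^n\to\R^{k+n}$. The frame of a
framed tangle is a map $W\to V_k$. For $V\subseteq V_k$ open, let $T_k[V]$ consist of the
framed cells whose frame takes values in $V$.

\begin{proposition}\label{planes}
Let $D$ be a pointed pliable $(k+n)$-simplicial space. Let $V\subseteq V_k$ be a
contractible open set containing the standard frame of $\{0\}\times\R^n$. Then evaluation
at $\ast$ is an equivalence $\Map_*(T_k[V],D)\to(\Omega^kD)_{0,\dots,0}$.
\end{proposition}

\begin{proof}
Divide the coordinates in any way into $n$ coordinates $x$ and $k$ coordinates $y$, and
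let $U\subseteq\Hom(\R^n,\R^k)$ be a brick. Let $T^U$ be formed from the unframed tangles
whose tangent planes are graphs of elements of $U$.

We can regard $\Gamma^U_{n,k}$ as $N(F')$ for a sheaf of pictures on $\R^{k+n}$. A picture
is a map $p$ which locally depends only on $x$, with $dp\in U$. A point $(x,y)$ lies in
$O_I$ if the $x_i$ with $i\in I$, and the $p_j$ with $j\in I$ and $p_j(x)=y_j$, have
independent differentials. Passing to the graph identifies germs, and the conditions
$O_I$, at points of the graph. By excision, $T^U$ is a Segal pushout of
$\Gamma^U_{n,k}\leftarrow\partial\Gamma\to\mathrm{pt}$, where $\partial\Gamma$ consists of
the cells whose box misses the graph.

Cover $\partial\Gamma$ by the $2k$ open conditions $y_j>p_j(x)$ and $y_j<p_j(x)$. By
convexity, a nonempty intersection of $r$ of these is equivalent to $\Gamma^{U''}_{n,k-r}$
for a brick $U''$, and its flat cells form the corresponding face of $\square^k$. Excision
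and Theorem \ref{graphs} show that the pair $(\Gamma^U_{n,k},\partial\Gamma)$ is
$\calP$-equivalent to its flat part $(\square^k,\partial\square^k)$. Hence
\begin{equation}\label{local}
\Map_*(T^U,D)\simeq\Map_*(\square^k/\partial\square^k,D),
\end{equation}
compatibly with inclusions of bricks.

Let $Q\subseteq GL_n(\R)$ be open, convex and nonempty. The frames which span the graph of
an element of $U$, and whose $x$-component lies in $Q$, form an open set
$U\times Q\subseteq V_k$. These sets are a basis in each chart, and
$T_k[U\times Q]\to T^U$ is an equivalence by convexity. By Corollary \ref{sheaf},
$\Map_*(T_k[-],D)$ is a sheaf on $V_k$. By \eqref{local}, its sections over a basic set
map by an equivalence to each stalk there, so it is locally constant. Its sections over
the contractible set $V$ thus agree with its stalk at the standard frame
\cite[\S A.2]{HA}. Taking $y$ to be the first $k$ coordinates in \eqref{local} identifies
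that stalk with $(\Omega^kD)_{0,\dots,0}$, by evaluation at $\ast$.
\end{proof}

\subsection{Passage to Infinite Codimension}\label{sec-stable}

We first dispose of the noninvertible natural transformations.

\begin{lemma}\label{groupoid}
The $(\infty,n)$-category $\Fun^\otimes(\Bord_n^{(X,\zeta)},\calC)$ is an
$\infty$-groupoid.
\end{lemma}

\begin{proof}
There is nothing to prove if $n=0$. Otherwise every object $x$ of the source is
dualizable, and we can test invertibility on components at objects. A monoidal
transformation $u:Z\to Z'$ is invertible, since the dual of $u_{x^\vee}$ is inverse to
$u_x$. To treat higher morphisms, let $a$ and $b$ be the functors on $\Hom(Z,Z')$ which
take components at $x$ and $x^\vee$, and put $\theta(v,w)=Z'(\ev_x)\circ(v\otimes w)$.
Then $\theta(a,b)$ is constant, and $\theta(au,-)$ and $\theta(-,bu)$ are equivalences for
every $u$.

These two properties force $a$ and $b$ to invert all morphisms. For $\alpha:u\to u'$, the
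invertible morphism $\theta(a\alpha,b\alpha)$ factors both as
$\theta(au',b\alpha)\,\theta(a\alpha,bu)$ and as $\theta(a\alpha,bu')\,\theta(au,b\alpha)$.
So $a\alpha$ and $b\alpha$ have inverses on both sides. The induced functors on
$\Hom(u,u')$ then have the same two properties, and we continue by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $M_k=\Map_*(T_k^g,B^k\calC)$, using framed tangles. By Lemma \ref{groupoid} and
\eqref{tower}, we must show that $\varprojlim M_k\to\calC^\sim$ is an equivalence.

By Proposition \ref{nerve} we can write $B^{k+n}\calC=GD$ with $D$ pliable. Then
$\Omega^nD$ is pliable, and $G\Omega^nD=B^k\calC$. Corollary \ref{compare} identifies the
transition map $M_{k+n}\to M_k$ with
\[ \Map_*(T_{k+n},D)\to\Map_*(T_k,\Omega^nD). \]
Let $J\in V_{k+n}$ be the inclusion of the first $n$ coordinates, and let $V$ be the set
of frames joined to $J$ by a line segment in $V_{k+n}$. This set is open and star-shaped,
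and it contains the image of $V_k$. The transition map therefore factors, over
$\calC^\sim$, through $\Map_*(T_{k+n}[V],D)$. By Proposition \ref{planes}, this space maps
by an equivalence to $\calC^\sim$.

On the fibers over a point of $\calC^\sim$, each map $M_{k+n}\to M_k$ thus factors through
a contractible space. The limit of these fibers is therefore contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainX}]
Choose pliable $D_k$ with $GD_k=B^k\calC$. For a topological space $Y$ over $BO(n)$,
Corollary \ref{compare} identifies the $k$th term of \eqref{tower} with
$\Map_*(T_k^Y,D_k)$, naturally in $Y$. This functor inverts weak homotopy equivalences: a
tangential structure is a section of a bundle with fiber $\widetilde Y$ over a manifold,
so a weak equivalence in $Y$ induces an equivalence in $T_k^Y$.

By Corollary \ref{sheaf}, the functor is a sheaf on each $Y$. It therefore carries
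disjoint unions to products, and double mapping cylinders to pullbacks. Hence it carries
all colimits of spaces over $BO(n)$ to limits. By \eqref{tower} and Lemma \ref{groupoid},
so does $Y\mapsto\Fun^\otimes(\Bord_n^Y,\calC)$. Writing $X$ as the colimit of its points,
we obtain
\[
\Fun^\otimes(\Bord_n^{(X,\zeta)},\calC)
\simeq\varprojlim_{x\in X}\Fun^\otimes(\Bord_n^{(x,\zeta_x)},\calC)
\simeq\Map_{O(n)}\bigl(\widetilde X,\Fun^\otimes(\Bord_n^{\fr},\calC)\bigr).
\]
Now apply Theorem \ref{main}.
\end{proof}

\end{document}
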